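\documentclass[a4paper,11pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\a}{\mathbf a}
\newcommand{\ab}{\overline{\mathbf a}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
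\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathscr H}
\newcommand{\ep}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\er}{\mathfrak e}
\renewcommand{\d}{\mathrm d}
\newcommand{\step}[2]{\smallskip\textit{Step #1: #2.}}

\title[Chapman--Enskog expansion and fluctuations]{Chapman--Enskog expansion and non-equilibrium fluctuations for particle systems in continuous space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider non-gradient systems of interacting diffusions with Poisson reversible measures and measurable coefficients, started out of equilibrium on a torus of side $L$, in any dimension $d$. We prove that the mean density is described, up to an error $L^{-d+\ep}$, by a local equation: the nonlinear heat equation with $d-1$ higher-order corrections. The fluctuations around this deterministic profile have size $L^{-d/2}$ and are asymptotically Gaussian.

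\bigskip
\noindent\textsc{MSC 2020:} 82C22, 35B27, 60K35, 60F05.

\medskip
\noindent\textsc{Keywords:} interacting particle system, hydrodynamic limit, Burnett coefficients, non-equilibrium fluctuations.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns Brownian particles whose diffusivity depends on the positions of their neighbors, in such a way that every homogeneous Poisson measure is reversible. The model does not satisfy the gradient condition. Giunti, Gu and Mourrat \cite{GGM} obtained an algebraic rate for the finite-volume approximations of its bulk diffusion matrix. Together with Nitzschner \cite{GGMN}, they proved that this matrix is smooth in the density, as a step towards a quantitative hydrodynamic limit. The long-term goals named in \cite{GGM} are to describe the density with precision $L^{-d/2}$ in a system of size $L$, and to understand the fluctuations out of equilibrium. Equilibrium fluctuations were studied in \cite{GMN}.

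We reach both goals in every dimension, with no smallness or continuity assumption on the coefficients. In high dimension, the nonlinear heat equation cannot be expected to have precision $L^{-d/2}$, since it ignores deterministic corrections of order $L^{-1},L^{-2},\dots$. In kinetic theory, such corrections are produced formally by the Chapman--Enskog expansion, and their coefficients are called Burnett coefficients \cite{CC}. We prove that the first $d-1$ corrections exist, are local, and have smooth coefficients. They describe the mean density up to an error $L^{-d+\ep}$, which is essentially the square of the size of the fluctuations. We also prove a central limit theorem around the corrected profile.

Hydrodynamic limits of non-gradient systems go back to Varadhan \cite{Var}; see also \cite{FUY,KL}. For the non-gradient exclusion process, Funaki, Gu and Wang \cite{FGW} obtained a rate $L^{-c}$ with a small exponent. For the model considered here, we do not know of an earlier proof of the hydrodynamic limit, even without a rate. The first correction to a hydrodynamic equation was identified for certain exclusion processes in dimensions $d\ge3$ by Landim, Olla and Yau \cite{LOY} and by Janvresse \cite{Jan}. Non-equilibrium fluctuations were obtained by Chang and Yau \cite{CY} for a gradient model in dimension one, and in dimensions $d\le3$ by Jara and Menezes \cite{JM} for weakly asymmetric exclusion and by Landim and Sethuraman \cite{LS} for gradient exclusion processes.

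We use relative entropy only to obtain a small algebraic rate, which we then propagate down to boxes of side $L^\delta$. In such boxes the system is in equilibrium, in a sense strong enough to transfer estimates holding with overwhelming probability. The central step replaces a sum of microscopic currents by a martingale, a polynomial of the coarse-grained density, and a sum of currents of the same kind that is smaller by a power of $L$. This step barely increases the length scale, so it can be repeated until the currents have disappeared. The resulting polynomials are not explicit. We identify them by applying the same identity to other initial conditions and to systems of other sizes. The Burnett coefficients arise in this way as limits of Cauchy sequences.

Several tools are borrowed. The relative entropy method is due to Yau \cite{Yau}, and spatially localized entropies to Fritz \cite{Fri}. We localize with the averaged conditional expectations of \cite{Gu,GGM}. Correctors that do not depend on the density were built in \cite{FGW}, and our Lipschitz truncation follows the semigroup approach of \cite{ABT}. In equilibrium, a non-gradient semigroup was compared with a constant-coefficient one through the chaos expansion in \cite{GY}. The notation $\prec$ comes from \cite{EKY}.

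\section{Precise statement of the main results}

A configuration is a locally finite sum $\mu$ of Dirac masses, and we write $\mu(\varphi)=\int\varphi\,\d\mu$. Let $\a_\circ$ be a measurable map from configurations on $\R^d$ to symmetric matrices such that
\begin{equation}\label{e.ass}
\mathrm{Id}\le\a_\circ(\mu)\le\Lambda\,\mathrm{Id},\qquad \a_\circ(\mu)\text{ depends only on the restriction of $\mu$ to }B_{1/2}.
\end{equation}
Let $\a(\mu,x)$ be the value of $\a_\circ$ at the configuration seen from $x$. On $\T_L=\R^d/L\mathbb Z^d$, we consider the process $\mu_t=\sum_i\delta_{X_i(t)}$ with generator $\sum_i\nabla_{x_i}\cdot\a(\mu,x_i)\nabla_{x_i}$, defined for each number of particles through its Dirichlet form. Its law is denoted by $\bP$.

Let $\P_\rho$ be the Poisson measure with intensity $\rho$. For a cube $Q$, let $\cH^1_0(Q)$ be the closure, in the norm $\E_\rho[\phi^2+\sum_{x\in\mu}|\nabla_x\phi|^2]^{1/2}$, of the smooth functions that depend only on the particles in a compact subset of $Q$. Set
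\begin{equation}\label{e.dir}
p\cdot\ab(Q,\rho)p=\inf_{\phi\in\cH^1_0(Q)}\frac1{\rho|Q|}\E_\rho\Big[\sum_{x\in\mu\cap Q}(p+\nabla_x\phi)\cdot\a(\mu,x)(p+\nabla_x\phi)\Big].
\end{equation}
The bulk diffusion matrix $\ab(\rho)$ is the limit of $\ab(Q,\rho)$ as $Q\uparrow\R^d$.

Given a positive $u_0\in C^\infty(\T_1)$, we let $\mu_0$ be a Poisson process with intensity $u_0(\cdot/L)$, and study the empirical density
\[
\Pi^L_t(h)=L^{-d}\mu_{L^2t}\big(h(\cdot/L)\big),\qquad h\in C^\infty(\T_1).
\]
A \emph{differential polynomial of order $k$} is a finite sum of terms $c(u)\,\partial^{\alpha_1}u\cdots\partial^{\alpha_m}u$, where the $\alpha_i$ are non-zero spatial multi-indices with $\sum|\alpha_i|=k$. Given differential polynomials $X_k$ and $B_k$ of order $k$, consider
\begin{equation}\label{e.CE}
\partial_tu=\nabla\cdot(\ab(u)\nabla u)+\sum_{k=1}^{d-1}L^{-k}X_{k+2}[u],\qquad u(0)=u_0+\sum_{k=1}^{d-1}L^{-k}B_k[u_0].
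\end{equation}
We solve \eqref{e.CE} in powers of $L^{-1}$, and write $u^L=\sum_{k=0}^{d-1}L^{-k}u^{(k)}$ for the truncated solution. Thus $u^{(0)}$ solves the nonlinear heat equation, and each further $u^{(k)}$ solves its linearization, with a source determined by the previous terms.

\begin{theorem}[Chapman--Enskog expansion]\label{t.CE}
Let $d\ge1$ and assume \eqref{e.ass}. There exist unique differential polynomials $X_3,\dots,X_{d+1}$ and $B_1,\dots,B_{d-1}$, with coefficients in $C^\infty(0,\infty)$ depending only on $\a_\circ$, such that for every $u_0$, $h$, $t>0$ and $\ep>0$,
\[
\Big|\bE\,\Pi^L_t(h)-\int_{\T_1}h\,u^L(t)\Big|\le CL^{-d+\ep},
\]
where $C$ does not depend on $L$.
\end{theorem}

The terms $B_k$ record the effect of the initial layer. We now define the fluctuation field with a deterministic centering,
\[
Y^L_t(h)=L^{d/2}\Big(\Pi^L_t(h)-\int_{\T_1}h\,u^L(t)\Big).
\]

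\begin{theorem}[Non-equilibrium fluctuations]\label{t.CLT}
Let $d\ge1$, assume \eqref{e.ass}, and write $u=u^{(0)}$. Fix $t_1,\dots,t_n>0$ and $h_1,\dots,h_n\in C^\infty(\T_1)$. Let $H^j$ solve $\partial_sH^j+\ab(u):\nabla^2H^j=0$ with $H^j(t_j)=h_j$, and set $H(s)=\sum_jH^j(s)\mathbf 1_{s\le t_j}$ and
\[
\mathsf v=\int_{\T_1}u_0H(0)^2+2\int_0^\infty\!\!\int_{\T_1}u\,\nabla H\cdot\ab(u)\nabla H .
\]
There exist $c>0$ and $C<\infty$ such that
\[
\Big|\bE\exp\Big(\mathrm i\sum_jY^L_{t_j}(h_j)\Big)-e^{-\mathsf v/2}\Big|\le CL^{-c}.
\]
Moreover, for every $\ep>0$ there is $\ep'>0$ such that $\bP[|Y^L_{t_1}(h_1)|>L^\ep]\le\exp(-L^{\ep'})$ for large $L$.
\end{theorem}

In other words, the finite-dimensional distributions of $Y^L$ converge to those of the solution of
\[
\partial_tY=\nabla^2:(\ab(u)Y)+\nabla\cdot\big(\sqrt{2u\,\ab(u)}\,\xi\big),
\]
where $\xi$ is a space-time white noise and $Y_0$ is an independent white noise of variance $u_0$.

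\begin{remark}
For the uncorrected equation, the two theorems give
\[
\Big|\Pi^L_t(h)-\int h\,u^{(0)}(t)\Big|\le L^{-d/2+\ep}+CL^{-1}
\]
with overwhelming probability. If $\a_\circ$ is invariant under $x\mapsto-x$, then by uniqueness the $X_k$ and $B_k$ of odd order vanish. In this case $L^{-1}$ improves to $L^{-2}$, and for $d\le3$ one can center Theorem~\ref{t.CLT} at $u^{(0)}$. We expect that the exponent $d$ in Theorem~\ref{t.CE} cannot be improved, because at order $L^{-d}$ the covariance of $Y$ should feed back into the mean in a non-local way. We do not prove this.
\end{remark}

Section~\ref{s.set} sets up the framework, and Section~\ref{s.cor} constructs Lipschitz correctors. In Section~\ref{s.hyd} we prove the hydrodynamic limit on all mesoscopic scales. Sections~\ref{s.loc} and~\ref{s.exp} contain the elimination of currents. In Section~\ref{s.flu} we prove Theorem~\ref{t.CLT} with centering by the mean. Theorem~\ref{t.CE}, which allows us to change the centering, is proved in Section~\ref{s.CE}.

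\section{Setting and functional framework}\label{s.set}

\subsection{Functions and fields}
A \emph{field} $G$ assigns a vector $G_x(\mu)$ to each particle $x$ of each configuration $\mu$. Examples are gradients $\nabla f$ and ordinary vector fields $F(x)$. We write
\[
G\cdot G'=\sum_{x\in\mu}G_x\cdot G'_x,\quad |G|^2=G\cdot G,\quad(\a G)_x=\a(\mu,x)G_x,\quad\nabla\cdot G=\sum_i\nabla_{x_i}\cdot G_{x_i},
\]
so that the generator is $\nabla\cdot\a\nabla$. A subscript, as in $G\cdot_UG'$, restricts the sum to the particles in $U$. We let $N_U=\mu(U)$, and $\F_U$ is generated by the configuration in $U$. A field is \emph{local in $U$} if it is $\F_U$-measurable and vanishes at the particles outside a compact subset of $U$.

For a cube $B$ of side $\ell$, the operator $\E_B$ resamples the particles in $B$ uniformly, keeping their number and the exterior configuration fixed. We set $\|f\|_B^2=\E_B[f^2]$ and $\|G\|_B^2=\E_B[G\cdot_BG]$. By tensorization, $\E_B$ satisfies the Poincar\'e and logarithmic Sobolev inequalities with constant $C\ell^2$, uniformly in $N_B$.

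When a constant reference density $\rho_*$ is fixed, we write $\P=\P_{\rho_*}$, $\E=\E_{\rho_*}$ and $\ab=\ab(\rho_*)$, and $p_t$ is the heat kernel of $\nabla\cdot\ab\nabla$. For a probability density $g$ with respect to $\P$, we set
\[
g_U=\E[g\mid\F_U],\qquad H_U(g)=\E[g_U\log g_U],\qquad I_U(g)=\E[|\nabla g_U|_U^2/g_U].
\]
We omit $U$ when it is the whole torus.

\subsection{Results from earlier work}
We fix $0<\rho_-<\rho_+$ such that the range of $u_0$ lies in $(\rho_-,\rho_+)$. The following facts hold for coefficients with range of dependence at most $1$.

First, $\ab$ is smooth, $\mathrm{Id}\le\ab\le\Lambda\,\mathrm{Id}$, and each derivative is bounded in terms of $d$ and $\Lambda$. This is the main theorem of \cite{GGMN}.

Second, if $Q$ has side $\ell$ and $\phi\in\cH^1_0(Q)$, then $\E_Q\sum_{x\in\mu}\nabla_x\phi=0$ and $\mathrm{Var}_\rho\,\phi\le C\ell^2\E_\rho|\nabla\phi|^2$; see \cite[Sections~2.2 and~3.1]{GGM}.

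Third, let $\psi_{Q,q}$ be the solution, with $\E_Q\psi_{Q,q}=0$, of the Neumann problem
\begin{equation}\label{e.neu}
\E_Q[(\a\nabla\psi_{Q,q}-q)\cdot_Q\nabla v]=0\qquad\text{for all }v\in H^1(Q^{N_Q}).
\end{equation}
It satisfies $\|\nabla\psi_{Q,q}\|_Q^2\le N_Q|q|^2$, and by \cite[Lemma~3.1]{GGMN} it is the optimizer of the dual problem of \cite{GGM}. Define $\ab_*$ by $\rho|Q|\,q\cdot\ab_*^{-1}(Q,\rho)q=\E_\rho[\nabla\psi_{Q,q}\cdot_Q\a\nabla\psi_{Q,q}]$. By \cite{GGM}, for cubes of side $\ell\in3^{\mathbb N}$,
\begin{equation}\label{e.rate}
|\ab(Q,\rho)-\ab(\rho)|+|\ab_*(Q,\rho)-\ab(\rho)|\le C\ell^{-\alpha_0}.
\end{equation}
Here $\alpha_0\in(0,1]$ and $C$ depend only on $d,\Lambda,\rho$, and can be chosen locally uniformly in $\rho$, as noted in \cite[Section~6]{GGMN}.

\subsection{Admissible systems}
We may assume that $\a$ is a smooth function of the positions, with range $1$. Indeed, average $\a(\mu,x)$ over small independent smooth displacements of the particles other than $x$. The resulting coefficients converge almost everywhere, so for fixed $L$ the finite-dimensional laws converge. The matrices $\ab_*(Q,\rho)$ converge for fixed $Q$. Hence $\ab$ converges in $C^\infty_{\rm loc}$, by \eqref{e.rate} and the derivative bounds. None of our estimates depends on the smoothness of $\a$, including the bounds on the derivatives of the coefficients of $X_k$ and $B_k$. The theorems therefore pass to the limit along a subsequence.

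Let $j_*=2d+2$, and fix $N_*\in[2\rho_+L^d,CL^d]$. An \emph{admissible system} is the process on $\T_L$, observed for a time at most $CL^2$, and started from a Poisson law conditioned to have at most $N_*$ particles. The intensity must be of the form $v(\cdot/L)$, where $v$ has values in $[\rho_-,\rho_+]$ and is bounded in $C^{j_*+5}$. The conditioning has an exponentially small effect. The starting time is $0$ unless stated otherwise. The \emph{mean} of the system is $m_t=\bE\mu_t$. Its \emph{profile} $\rho_t$ is the solution on $\T_L$ of $\partial_t\rho=\nabla\cdot(\ab(\rho)\nabla\rho)$ started from the initial intensity. We use the classical theory \cite{LSU} for this equation and its linearization.

With smooth coefficients, the process solves an SDE driven by Brownian motions $B_i$. For a time-dependent field we write $M(G)=\sum_i\int G_{X_i}\cdot\sqrt{2\a}\,\d B_i$. A martingale $\sum_i\int\zeta_i\cdot\d B_i$ is \emph{carried by} a space-time set if $\zeta_i(s)=0$ whenever $(s,X_i(s))$ is outside this set. We identify a martingale with its terminal value.

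\subsection{Stochastic domination and tilts}
We write $X\prec Y$, or $X=O_\prec(Y)$, if for every $\ep>0$ there is $\ep'>0$ such that $|X|\le L^\ep Y$ outside an event of probability $\exp(-L^{\ep'})$, for large $L$. This is always uniform in times, positions and test functions. A quantity is \emph{negligible} if, for some $\ep'>0$, it is at most $\exp(-L^{\ep'})$ outside an event of that probability.

In $\ell^C$, $r^{-c}$, $L^{C\ep}$ and $L^{C\sigma}$, the constants $c$ and $C$ depend only on $d,\Lambda,\rho_\pm$. Multiplicative constants and crude bounds $L^C$ may depend on all fixed parameters.

A \emph{tilt of cost $\kappa\ge1$} is a probability measure $\bQ\le e^\kappa\bP$. For deterministic $Y\ge L^{-C}$ we use three facts without further comment.
\begin{itemize}
\item If $X\prec Y$ and $\|X\|_{L^2}\le L^C$, the bound can be integrated over parameters. Also, for every $\ep>0$ there is $\ep'>0$ such that $\bE_\bQ|X|\le L^\ep Y$ for all tilts of cost $L^{\ep'}$.
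\item Conversely, if such bounds hold for $|\bE_\bQ X|$, then $X\prec Y$. To see this, condition on $\{\pm X>L^\ep Y\}$.
\item If $\langle M\rangle\prec Y^2$, then $M\prec Y$. If $X\prec Y$ and $\|X\|_{L^p}\le L^Cp$ for all $p$, then the Doob martingale of $X$ has bracket $\prec Y^2$. This is the Burkholder--Davis--Gundy inequality with $p=L^{\ep'}$.
\end{itemize}

Let $g_t$ be the density of $\mu_t$ under a tilt of cost $\kappa$. It is bounded. By Girsanov's theorem, it is the energy solution of the equation below, where $b$ is the conditional expectation of the Girsanov drift given $\mu_t$:
\begin{equation}\label{e.FP}
\partial_tg=\nabla\cdot(\a\nabla g-gb),\quad\int\E[g|b|^2]\le C\kappa,\quad\sup_tH(g_t)+\int I(g_t)\le C(L^d+\kappa).
\end{equation}
The last bound is the usual entropy dissipation estimate. For smooth $G$ local in $U$, Girsanov's theorem and an integration by parts give
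\begin{equation}\label{e.tilt}
|\bE_\bQ M(G)|^2\le C\kappa\int\E[g|G|^2],\qquad\Big|\bE_\bQ\int\nabla\cdot G\Big|^2\le\int\E[g|G|^2]\int I_U(g).
\end{equation}
Here $\int\nabla\cdot G$ stands for $\int\nabla\cdot G_s(\mu_s)\,\d s$. In particular, $\|\int\nabla\cdot G\|_{L^p}\le L^Cp$ whenever $|G|\le L^C$.

\section{Lipschitz correctors}\label{s.cor}

The optimizers in \eqref{e.dir} depend on the density, and we only control their gradients in $L^2$. Out of equilibrium we need the following substitute.

\begin{proposition}\label{p.cor}
There is $\alpha\in(0,1/2)$ such that, for every cube $B$ of side $\ell\ge C$, there is a smooth $\R^d$-valued function $\Phi_B$ of the particles in a compact subset of $B$ with
\begin{equation}\label{e.lip}
|\Phi_B|+|\nabla\Phi_B|\le\ell^C,\qquad\|\nabla\Phi_B\|_B^2\le CN_B,
\end{equation}
and with the following property. For $p\in\R^d$ and $\rho\in[\rho_-,\rho_+]$, set
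\[
W_B=\mathbf 1_B\big(\a(p+\nabla(p\cdot\Phi_B))-\ab(\rho)p\big),\qquad\omega_B=\ell^{-\alpha}+\big|N_B/|B|-\rho\big|\wedge1 .
\]
Then, for every $v\in H^1(B^{N_B})$,
\begin{equation}\label{e.R}
|\E_B[W_B\cdot\nabla v]|\le C|p|N_B^{1/2}\omega_B\|\nabla v\|_B .
\end{equation}
\end{proposition}

\begin{proof}
By linearity we take $p$ to be a basis vector. In Steps 1--3 we fix $\rho\in[\rho_-/2,2\rho_+]$ and $q=\ab(\rho)p$. We let $Q$ be centered at the origin, with side $\ell_1=\ell_0^2$, where $\ell_0\in3^{\mathbb N}$. We write $[f]^2=|Q|^{-1}\E_\rho|f|^2$, with fields restricted to $Q$.

\step1{Comparison of two correctors}
Let $\phi$ be the sum of the centered minimizers of \eqref{e.dir} over the subcubes $Q'$ of side $\ell_0$. They are independent, so $[\phi]\le C\ell_0$. By \eqref{e.neu}, the $\a$-energy of $p+\nabla\phi-\nabla\psi_{Q,q}$ equals
\[
\rho|Q|\big(p\cdot\ab(Q',\rho)p-2p\cdot q+q\cdot\ab_*^{-1}(Q,\rho)q\big)\le C|Q|\ell_0^{-\alpha_0}.
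\]
Let $\chi=\E_\rho[\psi_{Q,q}\mid\F_Q]-\sum_{x\in\mu\cap Q}p\cdot x$. The Jensen and Poincar\'e inequalities give
\[
[\nabla(\chi-\phi)]\le C\ell_0^{-\alpha_0/2},\qquad[\chi]\le C\ell_1\ell_0^{-\alpha_0/2}.
\]

\step2{Lipschitz truncation}
Fix the number $n\le4\rho_+|Q|$ of particles, and equip $Q^n$ with the uniform probability. By reflection, the orthogonal projection $\Pi$ onto gradients is a second-order Riesz transform on a torus. Its norm on $L^4(\ell^2)$ is bounded independently of the dimension, by \cite{St1} and transference. By interpolation, its norm on $L^s(\ell^2)$ tends to $1$ as $s\downarrow2$, uniformly in $n$. Since $\nabla\psi=\Pi((1-\a/\Lambda)\nabla\psi+q/\Lambda)$, we obtain $\|\nabla\chi\|_{L^s}\le C\sqrt n$ for some $s(\Lambda)>2$.

On the reflected torus, let $\mathsf M=\sup_{t>0}(e^{t\Delta}|\nabla\chi|^2)^{1/2}$. The maximal theorem for symmetric Markov semigroups \cite{St2} gives $\|\mathsf M\|_{L^s}\le C\sqrt n$. Integrating $\nabla\cdot e^{t\Delta}\nabla\chi$ in time gives $|\chi-e^{t\Delta}\chi|\le C\sqrt{nt}\,\mathsf M$. Applying the Cauchy--Schwarz inequality to the ratio of two Gaussian kernels gives $|\nabla e^{t\Delta}\chi(z)|\le C\mathsf M(x)$ for $|z-x|\le\sqrt t$. With $t=|x-y|^2$, these bounds show that $\chi$ is $C\sqrt n\lambda$-Lipschitz on $\{\mathsf M\le\lambda\}$. A Lipschitz extension $\tilde\chi$ from this set satisfies
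\[
\|\nabla(\tilde\chi-\chi)\|_{L^2}^2\le Cn\int_{\{\mathsf M>\lambda\}}\mathsf M^2\le Cn^{1+s/2}\lambda^{2-s}.
\]
We take $\lambda=\ell_1^C$, symmetrize and center $\tilde\chi$, and set $\tilde\chi=0$ for $n>4\rho_+|Q|$. Then $|\tilde\chi|+|\nabla\tilde\chi|\le\ell_1^C$, and $\tilde\chi$ satisfies the two bounds obtained for $\chi$ in Step 1.

\step3{Boundary condition}
Let $\theta=\ell_0^{-\alpha_0/3}$, and let $\mathsf Af$ be the average of $\E_\rho[f\mid\F_{sQ}]$ over $s\in[1-\theta,1-\theta/2]$. The gradient of $\mathsf Af$ at a particle has two parts: an average of conditional expectations of $\nabla f$, and $O(1/\theta\ell_1)$ times the jump of the martingale $\E_\rho[f\mid\F_{sQ}]$ at that particle \cite[Section~2.3]{GGM}. Hence $[\nabla\mathsf Af]\le[\nabla f]+C(\theta\ell_1)^{-1}[f]$.

Let $\phi'$ be the part of $\phi$ coming from subcubes inside $(1-\theta)Q$. Then $\mathsf A\phi'=\phi'$ and $[\nabla(\phi-\phi')]^2\le C\theta$. Taking $f=\tilde\chi-\phi'$, we find that $\Phi_{Q,\rho}=\mathsf A\tilde\chi$ satisfies
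\begin{equation}\label{e.close}
[p+\nabla\Phi_{Q,\rho}-\nabla\psi_{Q,q}]\le C\ell_0^{-\alpha_0/6}.
\end{equation}
The martingale $\E_\rho[\tilde\chi\mid\F_{sQ}]$ vanishes once more than $4\rho_+|Q|$ particles have been revealed. Therefore $|\Phi_{Q,\rho}|+|\nabla\Phi_{Q,\rho}|\le\ell_1^C$ for all configurations. A slight mollification of the positions makes $\Phi_{Q,\rho}$ smooth and preserves these bounds.

\step4{Removing the dependence on the density}
Take $\ell_1$ of order $\ell^{1/A}$, with $A$ large. Pack $B$ with translates of $Q$ whose unit neighborhoods $Q^+$ lie in $B$; a fraction $O(\ell_1/\ell)$ of the volume is left over. Let $\rho_j$ be a grid of mesh $|Q|^{-1}$. Let $\zeta_j$ be an associated smooth partition of unity, supported in $[\rho_-/2,2\rho_+]$, with sum $1$ on a fixed neighborhood of $[\rho_-,\rho_+]$. Let $\hat\rho=\mu(\varphi_B)/|B|$, where $\varphi_B\ge0$ is a smooth bump in $B$ with average $1$. We define
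\[
p\cdot\Phi_B=\sum_j\zeta_j(\hat\rho)\sum_Q\Phi_{Q,\rho_j}.
\]
Since $|\nabla\varphi_B|^2\le C\ell^{-2}\varphi_B$, the part of the gradient that falls on $\zeta_j(\hat\rho)$ has norm at most $\ell_1^C\ell^{-1}|B|^{1/2}\le\ell^{-1/2}|B|^{1/2}$. The first bound in \eqref{e.lip} follows.

Fix $N_B$ and write $\rho'=N_B/|B|$. If $\rho'\notin[\rho_-/4,4\rho_+]$, then $\Phi_B$ vanishes outside an event of probability $e^{-c|B|}$. Otherwise $|\hat\rho-\rho'|\le|Q|^{-1}$ outside an event of probability $2e^{-c|B|/|Q|^2}$, and only the boundedly many $j$ with $|\rho_j-\rho'|\le C|Q|^{-1}$ matter. For these $j$, a comparison of binomial and Poisson weights shows that the law of the configuration in $Q^+$ under $\E_B$ is at most $C\P_{\rho_j}$ on $\{N_{Q^+}\le C|Q|\}$. The exceptional events are harmless, because $\nabla\Phi_B$ is polynomially bounded and $\|\nabla\psi_{Q,q}\|_Q^2\le CN_Q$. This proves the second bound in \eqref{e.lip}, and hence \eqref{e.R} when $|\rho'-\rho|\ge c$.

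If $|\rho'-\rho|<c$, let $q=\ab(\rho')p$. By \eqref{e.close} and the Lipschitz continuity of $\ab$,
\[
\Big\|W_B-\sum_Q\mathbf 1_Q(\a\nabla\psi_{Q,q}-q)\Big\|_B\le CN_B^{1/2}\omega_B
\]
for small $\alpha$. The subtracted field is orthogonal to all gradients by \eqref{e.neu}, and \eqref{e.R} follows.
\end{proof}

We record two consequences. Write $\nabla g=2v\nabla v$ with $v=\sqrt g$, and split $v=\E_Bv+(v-\E_Bv)$. Then
\begin{equation}\label{e.S}
|\E_B[W_B\cdot\nabla g]|\le C|p|N_B^{1/2}\omega_B\|v\|_B\|\nabla v\|_B+\ell^C|p|\,\|\nabla v\|_B^2 .
\end{equation}
Indeed, the first part is covered by \eqref{e.R}. For the second part we use $|W_B|\le C|p|(N_B^{1/2}+\ell^C)$ and the Poincar\'e inequality. When $N_B>(\rho_++1)|B|$ we have $\omega_B\ge1$, and we bound the contribution of $N_B^{1/2}$ with $\|v-\E_Bv\|_B\le\|v\|_B$ instead.

Next, let $U$ be a union of disjoint cubes $B$. Let $H$ be the entropy of a law in $U$ relative to a Poisson law, and let $\omega_B$ be defined with the average intensity on $B$. Under this Poisson law, $N_B(|N_B/|B|-\rho|\wedge1)^2$ has a bounded exponential moment. The entropy inequality gives
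\begin{equation}\label{e.om}
\E\Big[g\sum_BN_B\omega_B^2\Big]\le C\big(H+|U|\ell^{-2\alpha}\big).
\end{equation}
Given a partition of the torus into cubes $B$ of side $\ell$ with centers $z_B$, and a vector field $F$, we set
\[
V_F=\sum_BF(z_B)\cdot\Phi_B .
\]
When a reference density is fixed, we center each $\Phi_B$ under $\P$. This does not change $\nabla V_F$.

\section{The hydrodynamic limit on mesoscopic scales}\label{s.hyd}

For a finite set $Z$, let $\tau(x)$ be the $\ell^\infty$ distance from $x$ to $Z$, and let $\U_\vs=\{\tau<\vs\}$. We abbreviate $\F_\vs,g_\vs,H_\vs,I_\vs$ for the objects attached to $\U_\vs$. We call $Z$ a \emph{cluster of size $r$} if it has boundedly many points, at mutual distances at least $20r$. The goal of this section is the following result.

\begin{proposition}\label{p.hyd}
There is $c_0\in(0,1/8]$ such that the following holds for every admissible system and every $\delta>0$.
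\begin{enumerate}
\item If $\lambda\in[L^\delta,L]$, and $\varphi$ is supported in a cube of side $\lambda$ with $|\nabla^j\varphi|\le\lambda^{-j}$ for $j\le3$, then
\begin{equation}\label{e.flat}
(\mu_t-\rho_t)(\varphi)\prec\lambda^{d/2}+\lambda^dL^{-c_0}.
\end{equation}
\item Let $Z$ be a cluster of size $r\in[L^\delta,L^{c_0/d}]$, and suppose that $|\rho_t-\rho_*|\le r^{-d/2}$ on $Z$. For every $\ep>0$ there is $\ep'>0$ such that every tilt of cost $L^{\ep'}$ satisfies
\begin{equation}\label{e.leq}
H_{3r}(g_t)+\int_{(t-r^2)_+}^tI_{3r}(g_s)\,\d s\le L^\ep .
\end{equation}
\end{enumerate}
\end{proposition}

\subsection{A global entropy bound}

\begin{lemma}\label{l.glob}
There is $\alpha_1\in(0,1/2]$ such that, under any tilt of cost $\kappa\le L^{1/2}$, the entropy $\mathsf H(t)$ of the law of $\mu_t$ relative to $\P_{\rho_t}$ is at most $CL^{d-\alpha_1}$.
\end{lemma}

\begin{proof}
Let $p=\nabla\log\rho_t$, $q=\ab(\rho_t)p$, $V=V_p$, $P=p+\nabla V$, $v=\sqrt g$ and $\eta=2\nabla v-vP$. We use \eqref{e.FP} and the identity $\partial_t\log\rho=\nabla\cdot q+p\cdot q$ to compute
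\begin{multline*}
\frac{\d}{\d t}\big(\mathsf H-\E[gV]\big)=-\E[\eta\cdot\a\eta]+\E[v\eta\cdot b]-\E[g\,\partial_tV]\\
-\E[v\eta\cdot(\a P-q)]+\E[g\,q\cdot\nabla V].
\end{multline*}
Let $\mathsf e_B^2=\|\nabla v\|_B^2+L^{-2}\|v\|_B^2$, and define $\omega_B$ with the average of $\rho_t$ on $B$. We claim that the contribution of $B$ to the last two terms, under $\E_B$, is at most
\begin{equation}\label{e.block}
\tfrac12\|\eta\|_B^2+CL^{-2}N_B\omega_B^2\|v\|_B^2+\ell^CL^{-1}\mathsf e_B^2 .
\end{equation}
If $N_B>(\rho_++1)|B|$, then $\omega_B\ge1$. The claim then follows from $|p|+|q|\le C/L$ and from
\begin{equation}\label{e.vPhi}
\|v\nabla\Phi_B\|_B\le CN_B^{1/2}\|v\|_B+\ell^C\|\nabla v\|_B,
\end{equation}
which is a consequence of \eqref{e.lip} and the Poincar\'e inequality.

In the other case, $P$ and $\a P-q$ have norm at most $\ell^C/L$ on $B$. We freeze $p$ and $\rho_t$ on $B$, and replace each undifferentiated $v$ by $\bar v=\E_Bv$. This costs at most $\ell^CL^{-1}\mathsf e_B(\|\eta\|_B+\mathsf e_B)$. It turns $\a P-q$ into $W_B$, and $\eta$ into the gradient of $2v-\bar v(\sum p\cdot x+p\cdot\Phi_B)$, so \eqref{e.R} applies. The term $g\,q\cdot\nabla V$ now has zero mean. This proves \eqref{e.block}.

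We sum \eqref{e.block} and use \eqref{e.om}, \eqref{e.FP} and $|V|+L^2|\partial_tV|\le\ell^CL^{d-1}$. Since $\mathsf H(0)\le C\kappa$, we get
\[
\mathsf H(t)\le CL^{-2}\int_0^t\mathsf H+C\big(\kappa+L^d\ell^{-2\alpha}+\ell^CL^{d-1}\big).
\]
We take $\ell$ to be a small power of $L$ and apply Gr\"onwall's lemma.
\end{proof}

We set $c_0=\alpha_1/(2d+2)$. The entropy inequality gives $|\bE_\bQ(\mu_t-\rho_t)(\varphi)|\le C(\sqrt{\lambda^d\mathsf H}+\mathsf H)$. This proves \eqref{e.flat} for $\lambda\ge L^{1-2c_0}$.

\subsection{Localized entropy}
Let the points of $Z$ be more than $6r$ apart. A \emph{local solution} is a family of bounded, $\F_{3r}$-measurable probability densities $g_t$ in $L^2_tH^1$, equal to a constant on $\{N_{\U_{3r}}>N_*\}$, that satisfies the equation in \eqref{e.FP} against test functions in $\cH^1_0(\U_{5r/2})$. For $1\le\mathsf b\le r/C$, let $\theta=r/\mathsf b$ and
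\[
w(\vs)=\theta^{-1}e^{-(\vs-r)/\theta}\mathbf 1_{[r,2r]}(\vs),\qquad S=\int wH_\vs\,\d\vs,\qquad D=\int wI_\vs\,\d\vs .
\]
By monotonicity, $H_r\le2S$ and $I_r\le2D$.

\begin{lemma}\label{l.loc}
Every local solution satisfies
\[
\frac{\d S}{\d t}+\frac12D\le C\frac{\mathsf b^3}{r^2}S+C\E[g|b|^2]+L^Ce^{-c\mathsf b}(1+H_{3r}+I_{3r}).
\]
\end{lemma}

\begin{proof}
By mixing $g$ with the constant density and passing to the limit, we may assume that $g$ is bounded below.

\step1{The test function}
For $y\notin\U_\vs$, let $\lambda_\vs(y)=\E[g(\mu+\delta_y)\mid\F_\vs]/g_\vs$, and let $\lambda(y)=\lambda_{\tau(y)}(y)$. The martingale $g_\vs$ is multiplied by $\lambda(y)$ when a particle is revealed at $y$. With $\mathsf h(\lambda)=\lambda\log\lambda-\lambda+1$, this gives
\begin{equation}\label{e.inc}
H_\vs-H_r=\rho_*\int_{r<\tau(y)<\vs}\E[g_{\tau(y)}\mathsf h(\lambda(y))]\,\d y .
\end{equation}
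The function $V=\int w\log g_\vs\,\d\vs$ belongs to $\cH^1_0(\U_{5r/2})$, and
\[
\nabla_xV=\int_{\tau(x)}^\infty w\,\nabla_x\log g_\vs\,\d\vs-w(\tau(x))\nabla\tau(x)\log\lambda(x).
\]
Mollifying in time, we obtain $S'=-\E[\nabla V\cdot(\a\nabla g-gb)]$.

\step2{Boundary layers}
Let $i_\vs(x)=\rho_*\E[(|\nabla_xg_\vs|^2/g_\vs)(\mu+\delta_x)]$. It increases with $\vs$ by convexity, and $I_\vs=\int_{\U_\vs}i_\vs$. Set
\[
\mathsf w=\min(1,e^{-(\tau-r)/\theta})\mathbf 1_{\tau<2r},\qquad j=\rho_*\E[g_\tau\lambda\log^2\lambda]\mathbf 1_{r<\tau<2r}.
\]
If $\vs\ge\tau(x)+1$, then $\a(\mu,x)$ is $\F_\vs$-measurable, and the first part of $\nabla_xV$ contributes at most $-w\,i_\vs(x)$ to $S'$. In all other terms we condition on $\F_{\tau(x)+1}$ and apply the Cauchy--Schwarz inequality. This gives
\[
-\E[\nabla V\cdot\a\nabla g]\le-D+\frac C\theta\int\mathsf w\big(i_{\tau+1}+\sqrt{i_{\tau+1}\,j}\big),\qquad\E[g|\nabla V|^2]\le2D+\frac2{\theta^2}\int\mathsf wj .
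\]
Since $\mathsf w\le2\int_{\tau+1}^\infty w+2e^{-\mathsf b}$, we have $\int\mathsf w\,i_{\tau+1}\le2D+2e^{-\mathsf b}I_{3r}$. For large $\theta$ we deduce
\[
S'+\tfrac12D\le C\theta^{-2}\int\mathsf wj+C\E[g|b|^2]+Ce^{-\mathsf b}I_{3r}.
\]

\step3{The jump term}
Distinguishing whether $\lambda\le e^{\mathsf b}$, we have
\[
\lambda\log^2\lambda\le C\mathsf b\,\mathsf h(\lambda)+Ce^{-c\mathsf b}\lambda^{1+1/d}.
\]
By \eqref{e.inc}, the first term contributes at most $C\mathsf b(S+e^{-\mathsf b}H_{3r})$ to $\int\mathsf wj$. For the second term, fix $\vs$ and let $f=\sqrt{\lambda_\vs}$ on $\U_{3r}\setminus\U_\vs$. The trace and Gagliardo--Nirenberg inequalities give
\[
\int_{\partial\U_\vs}f^{2+2/d}\le C\|f\|_{H^1}^2\|f\|_{L^2}^{2/d}.
\]
The quantity $\rho_*\|f\|_{L^2}^2$ is a conditional mean number of particles under $g$. It is at most $L^C$, because $g$ is constant beyond $N_*$ particles. Also $\rho_*\E[g_\vs\|\nabla f\|_{L^2}^2]\le I_{3r}$ by convexity. Integrating over $\vs$, we get $\int_{r<\tau<2r}\E[g_\tau\lambda^{1+1/d}]\le L^C(1+I_{3r})$.
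\end{proof}

\begin{lemma}\label{l.flateq}
Assume that \eqref{e.flat} holds on all scales $\ge\lambda\ge L^\delta$. Let $\ep>0$ and $r\ge\lambda L^\ep$. Suppose that $|\rho_s-\rho_*|\le\eta$ on $\U_{3r}$ for $s\in[(t-2r^2)_+,t]$, where $\eta\ge L^{-c_0}$. If $\ep'$ is small, every tilt of cost $L^{\ep'}$ satisfies
\[
\sup_{s\in[(t-r^2)_+,t]}H_r(g_s)+\int_{(t-r^2)_+}^tI_r(g_s)\,\d s\le\mathfrak H:=L^{C\ep}(1+r^d\eta^2).
\]
\end{lemma}

\begin{proof}
Let $k=\lfloor L^\ep\rfloor$. For $\vs\in[r,2r]$, cut each component of $\U_\vs$ into $k^d$ equal cubes $B$. By the logarithmic Sobolev inequality, the entropy conditional on the numbers $N_B$ is at most $C(r/k)^2I_\vs$. By Stirling's formula and $N_B\le N_*$, the entropy of the numbers is at most
\[
C\log L\sum_B\E\Big[g\Big(1+\frac{(N_B-\rho_*|B|)^2}{N_B+|B|}\Big)\Big].
\]
Let $\varphi_B$ be a smooth bump in $B$ with average $1$. Given the numbers, the variables $(N_B-\mu(\varphi_B))^2/N_B$ are independent under $\P$ and have a bounded exponential moment. Under $g$, their sum is therefore bounded in mean by a constant times the sum of the conditional entropy and the number of cubes. The variables $\mu(\varphi_B)-\rho_*|B|$ are controlled by \eqref{e.flat}. Integrating against $w$, we obtain
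\[
S\le C(r/k)^2(\log L)D+\mathfrak H .
\]
We apply Lemma~\ref{l.loc} with $\mathsf b=L^{\ep/4}$ to the marginal of $g$ in $\U_{3r}$. Up to a term with negligible time integral,
\[
S'+\tfrac14D+kr^{-2}S\le Ckr^{-2}\mathfrak H+C\E[g|b|^2].
\]
We integrate from $t_0=(t-2r^2)_+$. If $t_0>0$, the value $S(t_0)\le L^C$ is damped by $e^{-k}$ before time $t-r^2$. If $t_0=0$, then $S(0)\le C(\kappa+r^d\eta^2)$. This bounds $S$ on $[(t-r^2)_+,t]$, and a second integration bounds $\int D$.
\end{proof}

\subsection{Descent of scales}
The next lemma is a replacement lemma whose error is proportional to the square root of the local entropy.

\begin{lemma}\label{l.rep}
Let $Z$ be a single point. Let $F(s,x)$ be a deterministic vector field, supported in $\U_{r/2}$ and defined on a time interval of length at most $r^2$, with $|F|+r|\nabla F|+r^2|\partial_sF|\le1$. Define $V_F$ with $\ell$ of order $r^\gamma$, for a small fixed $\gamma>0$. If a tilt satisfies $\sup H_r+\int I_r\le J$ on this interval, with $1\le J\le r^{d-c_0}$, then
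\[
\Big|\bE_\bQ\Big[\int\nabla\cdot((\a-\ab)F)-M(\nabla V_F)\Big]\Big|\le Cr^{d/2+1-c}J^{1/2}.
\]
The same bound holds for $\int\E[g_s\nabla\cdot((\a-\ab)F)]\,\d s$ if $g$ is a local solution with $b=0$.
\end{lemma}

\begin{proof}
By It\^o's formula, or by the equation for $g$, the quantity to estimate is
\[
-\int\E\big[((\a-\ab)F+\a\nabla V_F)\cdot\nabla g_r\big]-\big[\E[gV_F]\big]_{\rm start}^{\rm end}+\int\E[g\,\partial_sV_F].
\]
The $\Phi_B$ are independent, centered and bounded. By the entropy inequality, the last two terms are at most $\ell^C(r^dJ)^{1/2}$. In the first term, replacing $F$ by $F(z_B)$ on $B$ costs $C\ell r^{d/2}J^{1/2}$. By \eqref{e.S} and \eqref{e.om}, what remains is at most $Cr(J+r^d\ell^{-2\alpha})^{1/2}J^{1/2}+\ell^CJ$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.hyd}]
Part (2) follows from part (1) and Lemma~\ref{l.flateq}. For part (1), assume that \eqref{e.flat} holds on all scales $\ge\lambda$, where $L^\delta\le\lambda\le L^{1-2c_0}$. We prove it on scales $\lambda'\in[\lambda^{1-\beta},\lambda]$, for a fixed $\beta>0$. Finitely many such steps give the result.

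Let $\varphi$ be a test function of scale $\lambda'$ centered at $z$. Take $Z=\{z\}$, $\rho_*=\rho_t(z)$ and $r=\lambda L^\ep$, with $\ep$ small. Lemma~\ref{l.flateq} applies with $\eta=CL^{-c_0}$, and gives the hypothesis of Lemma~\ref{l.rep} with $J=\mathfrak H\le r^{d-c_0}$. Let $t_0=(t-\lambda^2)_+$, $\varphi_s=p_{t-s}*\varphi$ and $F=\nabla\varphi_s$. We cut off $\varphi_s$ outside $\U_{r/2}$, with a negligible error. By It\^o's formula,
\[
(\mu_t-\rho_*)(\varphi)=(\mu_{t_0}-\rho_*)(\varphi_{t_0})+M(F+\nabla V_F)+\Big(\int\nabla\cdot((\a-\ab)F)-M(\nabla V_F)\Big).
\]
Let $Y=\lambda'^{d/2}+\lambda'^d\eta$. We check that each of the three terms has $\bQ$-expectation $O(L^{C\ep}Y)$.

If $t_0>0$, then $\varphi_{t_0}$ is a combination of test functions of scale $\lambda$, with total weight $C(\lambda'/\lambda)^d$, and we use the induction hypothesis. If $t_0=0$, we use the concentration of the Poisson process.

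For the second term, \eqref{e.vPhi} and the entropy inequality give
\[
\E[g|F+\nabla V_F|^2]\le C\sum_B|B|\sup_B|F|^2+C\|F\|_\infty^2(H_r+\ell^CI_r).
\]
By the heat kernel bounds, the time integral of the right side is at most $C(\lambda'^d+J)$. This is at most $C\lambda'^d$ if $\beta$ is small, and we apply \eqref{e.tilt}.

For the third term, Lemma~\ref{l.rep} applies to $c\lambda'^3r^{-2}F$ and gives the bound $L^{C\ep}r^{-c}(r/\lambda')^{d+3}Y$. This suffices if $\beta$ is small.
\end{proof}

\section{Local observables}\label{s.loc}

In this section, $Z$ is a cluster of size $r$ to which \eqref{e.leq} applies, $\U=\U_{3r}$, and $0<\ep<\delta$ is small. Let $P_t$ be the semigroup of the dynamics in $\U$ with Neumann boundary conditions and no exterior particles. It is self-adjoint in $L^2(\P)$ and preserves the number of particles in each component of $\U$. All functions are set to zero on $\{N_\U>N_*\}$. All fields are smooth, local in $\U_r$, and bounded by $L^C$.

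Let $f$ be the density of the restriction of $\mu_s$ to $\U$ under $\bP$. Conditioning on $\{f>e^\kappa\}$ gives a tilt with $H_{3r}\ge\kappa$. Thus \eqref{e.leq} shows that, for every $\ep>0$,
\begin{equation}\label{e.ac}
\bP[f(\mu_s)>\exp(L^\ep)]\ \text{ is negligible.}
\end{equation}
In particular, an event in $\F_\U$ that is negligible under $\P$ is also negligible under $\bP$.

\subsection{Finite speed of propagation}

\begin{lemma}\label{l.speed}
Let $T\le r^2L^{-\ep}$ and $L^{-C}\le K\le L^C$. Let $\Psi$ be $\F_r$-measurable with $|\Psi|\le K$, and let $G_t$ be fields with $\sqrt T|G_t(\mu_{s+t})|\prec K$. Set
\[
\cA=\Psi(\mu_{s+T})+\int_0^T\nabla\cdot G_t(\mu_{s+t})\,\d t,\qquad\cA^\U=P_T\Psi+\int_0^TP_t\nabla\cdot G_t\,\d t .
\]
Up to a negligible error, $\cA=\cA^\U(\mu_s)+M$, where $M$ is the part of the Doob martingale of $\cA$ carried by $[s,s+T]\times\U$. Moreover, $\langle M\rangle\prec K^2$.
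\end{lemma}

\begin{proof}
By \eqref{e.tilt} and \eqref{e.leq} we have $\cA\prec K$, which gives the bound on the bracket. Let $\kappa=L^{\ep/6}$ and $\Omega=\{f(\mu_s)\le e^\kappa\}$. Let $0\le\mathsf Z\le2\cdot\mathbf 1_\Omega$ be a weight whose Girsanov drift after time $s$ vanishes on the particles in $\U$. We claim that
\begin{equation}\label{e.Z}
\bE[\mathsf Z(\cA-\cA^\U(\mu_s))]\ \text{ is negligible, uniformly in }\mathsf Z.
\end{equation}
Let $f_t$ be the density of the restriction of $\mu_{s+t}$ to $\U$ under $\mathsf Z\bP$. Since $f_0\le2e^\kappa$, the function
\[
g_t=1+\tfrac14e^{-\kappa}(f_t-P_tf_0)\ge\tfrac12+\tfrac14e^{-\kappa}f_t
\]
is a local solution with $b=0$ and $g_0=1$. Its entropy and its time-integrated Fisher information are at most $L^C$, by \eqref{e.FP} and the energy estimate for $P_t$. We apply Lemma~\ref{l.loc} with $\mathsf b=L^{\ep/3}$. Gr\"onwall's lemma gives $H_r(g_T)+\int_0^TI_r\le L^Ce^{-c\mathsf b}$. The expression in \eqref{e.Z} equals
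\[
4e^\kappa\Big(\E[(g_T-1)\Psi]-\int_0^T\E[G_t\cdot\nabla g_t]\,\d t\Big),
\]
so the claim follows from the Pinsker and Cauchy--Schwarz inequalities.

Taking for $\mathsf Z$ an indicator function of $\mu_s$, and using \eqref{e.ac}, we see that $\bE[\cA\mid\mu_s]-\cA^\U(\mu_s)$ is negligible. Let $N$ be the part of the Doob martingale on $[s,s+T]$ carried by the complement of $\U$, and let $\vartheta$ be the first time at which $|N|=1$. We subtract \eqref{e.Z} with $\mathsf Z=\mathbf 1_\Omega$ from \eqref{e.Z} with $\mathsf Z=\mathbf 1_\Omega(1+N_\vartheta)$. It follows that $\bE[\mathbf 1_\Omega N_\vartheta\cA]=\bE[\mathbf 1_\Omega N_\vartheta^2]$ is negligible. Hence $N$ is negligible.
\end{proof}

\subsection{Estimates in equilibrium}
In this subsection and the next, $\prec$ refers to $\P$. We call a field \emph{$K$-regular} if it has the form $G_x(\mu)=G(x,\mu-\delta_x)$ with the following properties. The function $G(x,\nu)$ vanishes for $x\notin\U_{r/2}$, depends only on the restriction of $\nu$ to $\U_{r/2}$, and has first derivatives bounded by $L^C$. Outside a negligible event, every $\nu$ obtained from $\mu$ by deleting at most $r^{1/4}$ particles satisfies, for all $x,y$ and $j\le d$,
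\begin{equation}\label{e.reg}
|\nabla_x^jG(x,\nu)|\le Kr^{-d/2-j},\qquad|\nabla_x^j\nabla_yG(x,\nu+\delta_y)|\le Kr^{-d-1-j}.
\end{equation}

\begin{lemma}\label{l.eq}
Let $1\le t\le r^2$ and $K\ge L^{-C}$.
\begin{enumerate}
\item If $|G_s|\prec K$, then $\int_0^tP_s\nabla\cdot G_s\,\d s\prec K\sqrt t$. If $|G|\prec K$, then $P_t\nabla\cdot G\prec K/\sqrt t$.
\item If $G$ is $K$-regular, then $P_t\nabla\cdot((\a-\ab)G)\prec Kr^{1-c}/t$.
\end{enumerate}
\end{lemma}

\begin{proof}
We take $K=1$ and test against a probability density $g_0\le e^\kappa$, with $\kappa=L^{\ep'}$. Then $g_s=P_sg_0\le e^\kappa$, and $\sup H_{3r}+\int I_{3r}\le2\kappa$. The first bound in (1) follows from the Cauchy--Schwarz inequality.

\step1{Integrated form of (2)}
Let $V=\sum_BG(z_B,\mu)\cdot\Phi_B$, with $\ell$ a small power of $r$. Then
\[
\E\Big[g_0\int_0^tP_s\nabla\cdot((\a-\ab)G)\,\d s\Big]=\E[(g_0-g_t)V]-\int_0^t\E\big[((\a-\ab)G+\a\nabla V)\cdot\nabla g_s\big]\,\d s .
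\]
By Hoeffding's inequality, all partial sums of the $\Phi_B$ over rectangles are $\prec\ell^Cr^{d/2}$. Summation by parts in each coordinate and \eqref{e.reg} give $V\prec\ell^C$. They also show that the field $\sum_B\Phi_B\cdot\nabla G(z_B,\cdot)$ has norm $\prec\ell^C/r$.

Let $p_B=G(z_B,\mu|_{B^c})$, which is constant under $\E_B$. Moving a particle out of $\U_{r/2}$, we see from \eqref{e.reg} that deleting it changes $G$ by at most $Cr^{-d}$. Hence $|G_x-p_B|\prec\ell^Cr^{-d/2-1/2}$ for $x\in B$. Consequently, $(\a-\ab)G+\a\nabla V$ differs from $\sum_BW_B$, taken with slopes $p_B$, by a field of norm $\prec\ell^Cr^{-1/2}$. We now apply \eqref{e.S} and \eqref{e.om}, with $|p_B|\le r^{-d/2}$. Negligible events contribute negligibly, since all fields are polynomially bounded. For $t\le2r^2$ we obtain
\[
\int_0^tP_s\nabla\cdot((\a-\ab)G)\,\d s\prec r(\ell^{-\alpha}+\ell^Cr^{-1/2})\le r^{1-c}.
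\]

\step2{Fixed times}
Let $\Xi(s)=\int_0^sP_{s'}\nabla\cdot G'\,\d s'$ for a time-independent field $G'$, and suppose that $\Xi(s)\prec A$ for $s\le2t$. It remains to show that $\Xi'(t)\prec A/t$. By the spectral theorem, $\Xi$ is analytic on the disc $|s-t|<t$, with $L^2$ norm at most $L^C$. Its Taylor polynomial at $t$ of degree $k=\lceil L^\ep\rceil$ therefore approximates it on $[t/2,3t/2]$ with negligible error. This polynomial is $\prec A$ on a grid of $Ck^2$ points. By Markov's inequality for polynomials, it is $\prec A$ on the whole interval, and its derivative at $t$ is $\prec k^2A/t$. Since $\ep$ is arbitrary here, the lemma follows.
\end{proof}

\subsection{Comparison with independent particles}
Let $\bar P_t$ be the semigroup of independent particles with transition kernel $p_t$.

\begin{lemma}\label{l.free}
Let $\Psi$ be $\F_{r/8}$-measurable with $|\Psi|\le1$, and let $r^2L^{-5\ep}\le T\le r^2L^{-\ep}$. Up to an error that is uniformly negligible on configurations with at most $N_*$ particles, $P_T\Psi=\bar P_T\Psi+\Xi$. Here $\Xi$ is $\F_\U$-measurable, has mean zero given the particle numbers in the components of $\U$, and satisfies $\Xi\prec r^{-c}L^{C\ep}$.
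\end{lemma}

\begin{proof}
Let $\chi$ be a smooth cutoff, equal to $1$ on $\U_{r/4}$ and supported in $\U_{r/2}$. Let $f_t(\mu)$ be the mean of $\bar P_t\Psi$ after each particle $x$ has been kept with probability $\chi(x)$. By the Gaussian tail of $p_t$, both $f_t-\bar P_t\Psi$ and $(\partial_t-\nabla\cdot\ab\nabla)f_t$ are uniformly negligible. Duhamel's formula gives the decomposition with
\[
\Xi=\int_0^TP_s\nabla\cdot((\a-\ab)\nabla f_{T-s})\,\d s .
\]
This function has the required conditional mean. Gaussian integration by parts gives $|\nabla f_t|\le Ct^{-1/2}$, uniformly in the number of particles.

We claim that $\nabla f_t$ is $K$-regular for $r\le t\le T$, with $K=Cr^{-1}(r^2/t)^C$. Up to negligible terms and factors of $\chi$, the left sides of \eqref{e.reg} are
\[
\int\nabla^{j+1}p_t(x-z)\,\bar\bE[\Psi(\nu_t+\delta_z)]\,\d z
\]
and the analogous double integral with a second factor $\nabla p_t(y-z')$. Here $\nu_t$ is the free evolution of the thinned configuration $\nu$. Using a partition of unity, we write $\nabla^{j+1}p_t(x-\cdot)$ as a sum of functions $\varphi$ of integral zero, supported in cubes $Q$ of side $2\sqrt t$, with $\sum|Q|\|\varphi\|_\infty\le Ct^{-(j+1)/2}$. Only the cubes meeting $\U_{r/8}$ contribute. Outside a negligible event, each of them contains at least $ct^{d/2}$ particles of $\nu$.

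The law at time $t$ of each of these particles dominates a fixed multiple of the uniform law on $Q$. Condition on which particles use the uniform component, say $n$ of them, and on the positions of all other particles. By symmetry, the integral of $\varphi$ against $\Psi$ equals $|Q|$ times the mean of $\Psi\cdot\frac1{n+1}\sum_{i=0}^n\varphi(z_i)$, where the $z_i$ are independent and uniform in $Q$. It is thus at most $|Q|\|\varphi\|_\infty(n+1)^{-1/2}$. Averaging over $n$ gains a factor $Ct^{-d/4}$. For the double integral we use two disjoint groups of particles and gain this factor twice. This proves the claim.

Let $T'=Tr^{-c'}$. We use Lemma~\ref{l.eq}(1) for $s\le1$ and for $s\ge T-T'$, and Lemma~\ref{l.eq}(2) in between. This gives
\[
\Xi\prec T^{-1/2}+(T'/T)^{1/2}+r^{-c}(r^2/T')^C,
\]
and we take $c'$ small.
\end{proof}

\section{Elimination of the currents}\label{s.exp}

\subsection{Statement}
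We first recall the Poisson chaos expansion \cite[Chapters~12 and~18]{LP}. The multiple integral $\mathsf I_m(\varphi_1\otimes\dots\otimes\varphi_m)(\mu)$ is the coefficient of $z_1\cdots z_m$ in
\[
\prod_{x\in\mu}\Big(1+\sum_iz_i\varphi_i(x)\Big)\exp\Big(-\rho_*\sum_iz_i\int\varphi_i\Big).
\]
Suppose that $|(\mu-\rho_*)(\varphi_i)|\le A$ and $\mu(\varphi_i^2)\le A^2$ for all $i$. The bound $|1+w|\le e^{\mathrm{Re}\,w+|w|^2/2}$ and Cauchy's estimate on $|z_i|=1/(A\sqrt m)$ give
\begin{equation}\label{e.Im}
|\mathsf I_m(\varphi_1\otimes\dots\otimes\varphi_m)|\le(CA\sqrt m)^m .
\end{equation}
If $\Psi$ is bounded and $\F_U$-measurable, its chaos kernels $\psi_m$ are symmetric and supported in $U^m$, and
\begin{equation}\label{e.chaos}
\bar P_t\Psi=\sum_{m\ge0}\frac{\mathsf I_m(p_t^{\otimes m}*\psi_m)}{m!},\qquad\|\psi_m\|_{L^1}\le\sqrt{m!}\,(C|U|)^{m/2}\|\Psi\|_\infty .
\end{equation}
For a kernel $k(y_1,\dots,y_m)$, let $\|k\|_*$ be the supremum, over $i$ and $y_i$, of the integral of $|k|$ in the other variables.

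From now on we use the parameters
\begin{equation}\label{e.par}
0<\sigma\le c_0,\quad 0<\sigma'\le\frac\sigma{10},\quad\tfrac14L^{1-\sigma}\le R\le L^{1-\sigma},\quad\delta=\frac{\sigma'}{2d},\quad r_0=L^\delta,
\end{equation}
and $\ep$ is fixed and small in terms of $\delta$. Correctors are taken with $\ell$ of order $r_0^\gamma$.

\begin{proposition}\label{p.exp}
There is an integer $J$, depending on $\delta$, with the following property. Fix $\rho_*$, a point $x_*$, and times $s\le t\le s+CR^2$. Let $F$ be a deterministic vector field on $[s,t]$, supported within $RL^\ep$ of $x_*$, with $|F|+r_0|\nabla F|+r_0^2|\partial_tF|\le1$. Let $A$ be a deterministic $C^1$ matrix field with $|A-\ab|\le CL^{-\sigma'}$ on the support of $F$. For every admissible system with $|\rho_t(x_*)-\rho_*|\le\frac12L^{-\sigma'}$,
\[
\int_s^t\nabla\cdot((\a-A)F)=M(\nabla V_F)+M'+\cP+O_\prec(L^{-d}).
\]
The martingale $M'$ is carried by $[s-JR^2,t]\times\mathsf B$, where $\mathsf B$ is the ball of radius $CRL^\ep$ around $x_*$, and $\langle M'\rangle\prec r_0^{-c}R^{d+2}$. The term $\cP$ has one of the following forms.
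\begin{enumerate}
\item If the system started before $s-JR^2$, then $\cP$ is a finite sum
\[
\cP=\sum_{j=1}^J\sum_{m\ge1}\mathsf I_m\big(p_{R^2/2}^{\otimes m}*k_{j,m}\big)(\mu_{s-jR^2}),\qquad\|k_{j,m}\|_*\le r_0^{-c}R\,L^{(m-1)\sigma'/2},
\]
with symmetric kernels supported in $\mathsf B^m$, and $m$ bounded independently of $L$.
\item If the system starts at time $s$, then $\cP=\Theta(\mu_s)$, where $\Theta$ is a sum of $J$ terms $\int\Psi_\omega\,\d\omega$. In each term, for some $r\le L^{2\delta}$, the function $\Psi_\omega$ depends on a union $U_\omega\subset\mathsf B$ of boundedly many cubes of side at most $r$. For every cube $Q$ of side $r$,
\[
\int\|\Psi_\omega\|_\infty\mathbf 1_{U_\omega\cap Q\ne\emptyset}\,\d\omega\le r_0^{-c}R\,r^{d/2}.
\]
\end{enumerate}
The kernels $k_{j,m}$ and the function $\Theta$ do not depend on the system. For fixed $R$, they can be chosen to be the same for all sizes $L$ allowed by \eqref{e.par}.
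\end{proposition}

\subsection{One step of the elimination}
A \emph{current of scale $r$} is a bounded function that depends on a union of boundedly many disjoint cubes of side at most $r$, and has mean zero under $\P$ given the particle numbers in these cubes. A \emph{statistic of scale $r$} is a random variable $\mathcal S=\int\Psi_\omega(\mu_{t_\omega})\,\d\omega$, where $\d\omega$ is a finite measure and $\Psi_\omega$ is a current of scale $r$ depending on a set $U_\omega$. We say that it has \emph{size} $\Gamma$ if
\[
\int\|\Psi_\omega\|_\infty\mathbf 1_{t_\omega\in I,\ U_\omega\cap Q\ne\emptyset}\,\d\omega\le\Gamma r^{d/2+1}
\]
for every interval $I$ of length $r^2$ and every cube $Q$ of side $r$.

We use three observations. First, boundedly many sets of diameter $O(r)$ are always contained in $\U_{\mathsf r/8}$, for some cluster of size $\mathsf r\in[r,Cr]$ whose points lie in these sets. To see this, merge nearby points and enlarge the scale until the separation condition holds.

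Second, let $\Xi$ be $\F_\U$-measurable, with mean zero given the particle numbers, $\|\Xi\|_{L^2}\le L^C$, and $\Xi\prec K$ under $\P$. Truncate $\Xi$ at $L^\ep K$ and subtract the conditional mean. The result is a current bounded by $2L^\ep K$. It differs negligibly from $\Xi$ under $\P$, hence also under $\bP$ by \eqref{e.ac}.

Third, if $M_\omega$ is carried by $\mathsf C_\omega$ and $\langle M_\omega\rangle\prec K_\omega^2$, the Cauchy--Schwarz inequality for the integrands gives
\begin{equation}\label{e.over}
\Big\langle\int M_\omega\,\d\omega\Big\rangle\prec\Big(\sup_{s,x}\int K_\omega\mathbf 1_{(s,x)\in\mathsf C_\omega}\,\d\omega\Big)\int K_\omega\,\d\omega .
\end{equation}

\begin{lemma}\label{l.step}
In the setting of Proposition~\ref{p.exp}, let $\mathcal S$ be a statistic of size $\Gamma\le1$ and scale $r$, with $r_0\le r\le L^{2\delta-3\ep}$. Assume that it is located in a ball $\mathsf B$ as above, and that its times lie in $[s_1,t]$. Let $s_0$ be either $s_1-R^2$ or the starting time of the system, with $t-s_0\le CR^2$. Then
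\[
\mathcal S=M+\cP_0(\mu_{s_0})+\mathcal S'+O_\prec(L^{-d}).
\]
Here $\mathcal S'$ is a statistic of scale $rL^{3\ep}$ and size $r^{-c}L^{C\ep}\Gamma$, and $\langle M\rangle\prec L^{C\ep}\Gamma^2R^{d+2}$. All terms are located in $[s_0,t]$ and within $2RL^\ep$ of $\mathsf B$. In the two cases, $\cP_0$ is a term of the form (1), respectively (2), of Proposition~\ref{p.exp}, with $L^{C\ep}\Gamma$ in place of $r_0^{-c}$.
\end{lemma}

It is essential that $c$ and $C$ do not depend on the number of cubes on which the currents depend.

\begin{proof}
We normalize $\Gamma=1$. Let $T=r^2L^{2\ep}$. All clusters below have size of order $rL^{2\ep}\le L^{2\delta}$. The profile is within $L^{-\sigma'}$ of $\rho_*$ in the whole region, so Section~\ref{s.loc} applies. Also, by \eqref{e.flat}, the bound \eqref{e.Im} applies to Gaussian kernels of variance comparable to $T$, with $A\prec T^{-d/4}$.

\step1{From currents to polynomials}
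If $t_\omega<s_0+2T$, which only happens when $s_0$ is the starting time, we use Lemma~\ref{l.speed} to replace $\Psi_\omega(\mu_{t_\omega})$ by $P_{t_\omega-s_0}\Psi_\omega(\mu_{s_0})$ and a martingale. We put the first term into $\cP_0$.

For the other $\omega$, let $s_\omega\in s_0+T\mathbb N$ be such that $t_\omega-s_\omega\in[2T,3T)$. By Lemmas~\ref{l.speed} and~\ref{l.free}, up to a negligible error,
\[
\Psi_\omega(\mu_{t_\omega})=M_\omega+\Psi'_\omega(\mu_{s_\omega})+\bar P_{t_\omega-s_\omega}\Psi_\omega(\mu_{s_\omega}),
\]
where $\Psi'_\omega$ is a current with $\|\Psi'_\omega\|_\infty\le r^{-c}L^{C\ep}\|\Psi_\omega\|_\infty$. The $\Psi'_\omega$ go into $\mathcal S'$. The martingales satisfy the required bound by \eqref{e.over}.

We expand the last term by \eqref{e.chaos}. By \eqref{e.Im}, outside a negligible event its $m$-th term is at most $L^{-m\ep/4}\|\Psi_\omega\|_\infty$ for every $m$. We may therefore truncate the series at a bounded order $m_*$, with a total error $O_\prec(L^{-d})$. The term $m=0$ vanishes.

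\step2{Bounds on the kernels}
Let $\psi_{\omega,m}$ be the kernels of $\Psi_\omega$, and set
\[
k_m^\theta(s')=\frac1{m!}\int\mathbf 1_{s_\omega\ge s'}\;p^{\otimes m}_{t_\omega-s'-\theta}*\psi_{\omega,m}\,\d\omega,\qquad f_{s'}=\sum_{m=1}^{m_*}\mathsf I_m(k_m^0(s')).
\]
If $Q_1,\dots,Q_m$ are cubes of $U_\omega$, then $\mathsf I_m(\mathbf 1_{Q_1}\otimes\dots\otimes\mathbf 1_{Q_m})$ is a function of the particle numbers. Hence $\psi_{\omega,m}$ has integral zero on $Q_1\times\dots\times Q_m$. For $t'\ge T$ and $j\in\{0,1\}$, it follows that
\[
|\nabla^j(p_{t'}^{\otimes m}*\psi_{\omega,m})(y)|\le C\|\Psi_\omega\|_\infty\,r^{md/2+1}\,t'^{-(j+1)/2}\prod_{i=1}^m\sum_zp_{Ct'}(y_i-z),
\]
where $z$ runs over the centers of the cubes of $U_\omega$. We integrate in all variables but one, and sum over space-time cells using the definition of the size. This gives $Cr^{(m-1)d/2}\int_T^{CR^2}t'^{-(j+1)/2}\,\d t'$. Thus
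\begin{equation}\label{e.ker}
\|k_m^\theta(s')\|_*\le Cr^{(m-1)d/2}R,\qquad\|\nabla k_m^\theta(s')\|_*\le Cr^{(m-1)d/2}\log L,
\end{equation}
provided that all the times $t_\omega-s'-\theta$ involved are at least $T$. The kernels are negligible at distance $RL^\ep$ from $\mathsf B$, and we discard that part.

\step3{From polynomials to smaller currents}
The function $f_{s'}$ solves $(\partial_{s'}+\nabla\cdot\ab\nabla)f=0$ between the times in $s_0+T\mathbb N$, and its jumps are the polynomials from Step 1. By It\^o's formula, the sum of these polynomials is
\[
f_{s_0}(\mu_{s_0})+M(\nabla f)+\int_{s_0}^t\nabla\cdot((\a-\ab)\nabla f).
\]
On a step $(s'-T,s']$ of the grid, we have $k_m^0(t')=p^{\otimes m}_{T+s'-t'}*k_m^T(s')$. Hence $\nabla f_{t'}$ is a superposition, with weights $m|\nabla_{y_1}k_m^T(s')(y)|\,\d y$, of the fields
\[
G^y(x,\nu)=e\,\varphi_1(x)\,\mathsf I_{m-1}(\varphi_2\otimes\dots\otimes\varphi_m)(\nu),\qquad\varphi_i=p_{T+s'-t'}(\cdot-y_i),
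\]
where $e$ is a unit vector. We cut off each $\varphi_i$ at distance $rL^{2\ep}$. The error is negligible by \eqref{e.tilt}.

By \eqref{e.Im}, $|G^y|\prec T^{-md/4}$ under both $\bP$ and $\P$. The gradient of $\mathsf I_{m-1}$ at a particle is a sum of terms $\nabla\varphi_i\,\mathsf I_{m-2}$, so \eqref{e.Im} also shows that $G^y$ is $K$-regular with $K=L^{C\ep}T^{-md/4}$. Here $C$ does not depend on $m$.

We apply Lemma~\ref{l.speed} to the integral of $\nabla\cdot((\a-\ab)G^y)$ over the step. The resulting martingale has bracket $\prec T^{1-md/2}$, and so does $M(G^y)$. By Lemma~\ref{l.eq}, with part (1) for times up to $1$ and part (2) afterwards, the function $\cA^\U$ can be replaced by a current bounded by $r^{-c}L^{C\ep}T^{1/2-md/4}$.

By \eqref{e.ker}, the $y$ whose cluster meets a given cube of side $rL^{3\ep}$ have total weight at most $L^{C\ep}r^{(m+1)d/2}$. Moreover,
\[
r^{(m+1)d/2}\,T^{1/2-md/4}\le L^\ep r^{d/2+1}.
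\]
The new currents therefore form a statistic of size $r^{-c}L^{C\ep}$. By \eqref{e.over}, the martingales have total bracket $\prec L^{C\ep}R^{d+2}$.

\step4{The terminal term}
If $s_0=s_1-R^2$, we write $k_m^0(s_0)=p_{R^2/2}^{\otimes m}*k_m^{R^2/2}(s_0)$, and use \eqref{e.ker} with $r^{d/2}\le L^{\sigma'/2}$. If $s_0$ is the starting time, we write $f_{s_0}$ as a superposition of the functions $\mathsf I_m(\varphi_1\otimes\dots\otimes\varphi_m)$, with weights $k_m^T(s_0)(y)\,\d y$. We truncate these functions at $L^\ep T^{-md/4}$, and \eqref{e.ker} gives the bound in (2).
\end{proof}

\subsection{Proof of Proposition~\ref{p.exp}}
We cut $[s,t]$ into intervals of length at most $r_0^2L^{-\ep}$, and split $F$ by a partition of unity at scale $r_0$. Let $F'$ be one of the pieces, and let $\cA=\int\nabla\cdot((\a-A)F')$. We apply Lemma~\ref{l.rep} with \eqref{e.leq}, and treat $(\ab-A)F'$ by \eqref{e.tilt}. This gives
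\[
\cA-M(\nabla V_{F'})\prec r_0^{d/2+1-c}.
\]
The same lemma, applied to the local solutions $P_tg_0$, gives $\cA^\U\prec r_0^{d/2+1-c}$ under $\P$. By Lemma~\ref{l.speed}, $\cA$ is the sum of $M(\nabla V_{F'})$, a martingale carried by its cell with bracket $\prec r_0^{d+2-2c}$, a current, and a negligible error. These currents form a statistic of scale $6r_0$ and size $r_0^{-c}L^{C\ep}$.

We now apply Lemma~\ref{l.step} $J$ times. At the $j$-th application we take $s_0=s-jR^2$ in case (1), and $s_0=s$ in case (2). We first choose $J$ with $r_0^{-cJ/2}\le L^{-2d-3}$. We then choose $\ep$ so small that $L^{C\ep}\le r_0^{c/2}$ and that all scales remain below $L^{2\delta}$. The last statistic is then bounded by $L^{-d}$.

The currents and kernels were built from $F$, $A$, $\rho_*$, Neumann problems in cubes, and heat kernels, all within a ball of radius $o(L)$. The periodic and Euclidean heat kernels differ negligibly there. Otherwise $L$ enters only through thresholds such as $N_*$, $r_0$ and $L^\ep$, which can be kept fixed when $L$ varies by a bounded factor. This proves the last assertion. \qed

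\section{Fluctuations}\label{s.flu}

Fix an admissible system with profile $\rho$. Let $\cT$ be the set of functions on $\T_L$ with $|\nabla^j\varphi|\le R^{-j}$ for $j\le j_*$. For a signed measure $w$, let
\[
\|w\|=L^{-d}\sup_{\varphi\in\cT}|w(\varphi)| .
\]
Let $\cM_{s,t}\varphi$ be the value at time $s$ of the solution of $\partial_s\hat h+\ab(\rho_s):\nabla^2\hat h=0$ with $\hat h_t=\varphi$. For a path of measures $\nu$, the quantity
\[
\xi_{s,t}[\nu](\varphi)=\nu_t(\varphi)-\nu_s(\cM_{s,t}\varphi)
\]
measures the failure of $\nu$ to solve the linearized hydrodynamic equation. We consider test functions with
\begin{equation}\label{e.G}
|\varphi|\le1,\qquad|\nabla^j\varphi|\le GR^{1-j}\quad(1\le j\le j_*),\qquad\text{where }L^{-1}\le G\le R^{-1}.
\end{equation}
The operators $\cM_{s,t}$ preserve these bounds up to a constant. A path $\nu$ of positive measures is \emph{$\eta$-flat} if $|(\nu-\rho)*p_{R^2/2}|\le C\eta$ at the times considered, for each of the Gaussian kernels that occur. By \eqref{e.flat}, if a system has a profile within $\eta\ge L^{-c_0/2}$ of $\rho$, then its mean is $\eta$-flat, and so is $\mu$ outside a negligible event.

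\subsection{Linearization}

\begin{proposition}\label{p.lin}
There is $c_1(d,\Lambda,\rho_\pm)\in(0,c_0/2)$ such that, for $\sigma$ small enough, the following holds with some $T_0\le CR^2$. Let $\varphi$ satisfy \eqref{e.G}. On $[s,t]$ let $F=\nabla h$, where $\partial_sh+\nabla\cdot(\ab(\rho_s)\nabla h)=0$ and $h_t=\varphi$.
\begin{enumerate}
\item If $s=0$ and $t\le CR^2$, then $\xi_{0,t}[\mu](\varphi)=\mathrm{const}+M(F+\nabla V_F)+O_\prec(r_0^{-c}GRL^{d/2})$.
\item If $s\ge T_0$ and $t-s\le R^2$, there is a polynomial functional $\cN$ such that, for every admissible system started by time $s-T_0$ with profile within $L^{-2\sigma'}$ of $\rho$ on $[s-T_0,t]$,
\[
\xi_{s,t}[\mu](\varphi)=M(F+\nabla V_F)+M'+\cN[\mu]+O_\prec(1).
\]
The martingale $M'$ is carried by times in $[s-T_0,t]$, and $\langle M'\rangle\prec r_0^{-c}G^2R^2L^d$.
\end{enumerate}
In (2), there is a measure $\lambda$ on $[s-T_0,s]\times\cT$, of mass at most $L^{C\sigma}$, such that
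\[
\mathsf d(w):=\int|w_{s'}(\varphi')|\,\lambda(\d s',\d\varphi')\le CL^d\sup_{s'\in[s-T_0,s]}\|w_{s'}\|
\]
and such that, for $\eta\in[L^{-c_1},L^{-2\sigma'}]$ and $\eta$-flat paths $\nu,\nu'$ with $w=\nu-\nu'$,
\begin{align}
|\cN[\nu]-\cN[\nu']|&\le L^{\sigma'}\eta\,\mathsf d(w),\label{e.N1}\\
|\cN[\nu]-\cN[\nu']-D\cN[\nu']w|&\le L^{-d+C\sigma}\int|w_{s'}(\varphi')|^2\,\d\lambda .\label{e.N2}
\end{align}
\end{proposition}

\begin{proof}
By It\^o's formula,
\[
\xi_{s,t}[\mu](\varphi)=\mu_s(k_0)+M(F)+\int_s^t\nabla\cdot((\a-\ab(\rho))F),\qquad k_0=h_s-\cM_{s,t}\varphi .
\]
The two backward equations differ by a drift of size $1/L$, so Duhamel's formula gives $k_0\in CGR^2L^{-1}\cT$. We split $F$ by a partition of unity at scale $R$. To each piece we apply Proposition~\ref{p.exp}, with $A=\ab(\rho)$ and $\rho_*=\rho_t(x_*)$. The balls $\mathsf B$ overlap at most $CL^{d\ep}$ times, which is absorbed by $r_0^{-c}$. In case (1), we apply the bounded differences inequality to the sum of the functions $\Theta$, using the independence of the initial configuration in disjoint cubes of side $r$. This proves (1).

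\step1{Splitting the polynomials}
We turn to (2), and write $s_j=s-jR^2$. Let $\varphi_i=p_{R^2/2}(\cdot-y_i)$. By its generating function, $\mathsf I_m(\varphi_1\otimes\dots\otimes\varphi_m)(\nu)$ is a sum over the partitions of $\{1,\dots,m\}$. A singleton contributes a factor $(\nu-\rho_*)(\varphi_i)$, and a larger block $\pi$ contributes a constant times $\nu(\prod_{i\in\pi}\varphi_i)$. We use this formula as a definition for general measures $\nu$. For flat $\nu$, the factors are $O(L^{-\sigma'})$ and $O(R^{-d(|\pi|-1)})$, respectively.

We linearize the terms that contain only singletons at $\nu=\rho$. The bound on $\|k_{j,m}\|_*$ gives
\begin{equation}\label{e.one}
\xi_{s,t}[\mu](\varphi)=\mathrm{const}+M(F+\nabla V_F)+M'+\sum_{j=0}^J\mu_{s_j}(k_j)+\cN_0[\mu]+O_\prec(1),
\end{equation}
with $k_j\in r_0^{-c}GR\,\cT$ and $\cN_0[\rho]=0$. The constant, the $k_j$ and $\cN_0$ do not depend on the system.

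The functional $\cN_0$ satisfies \eqref{e.N1} and \eqref{e.N2} for all $\eta\in[L^{-c_0},L^{-2\sigma'}]$. For the singleton variables, $\lambda$ is a bounded multiple of $R^{-d}\d y$ on the functions $cR^dp_{R^2/2}(\cdot-y)$, $y\in\mathsf B$, summed over the balls and divided by their overlap. The bound on $\mathsf d$ follows by testing $w$ against the convolution of $p_{R^2/2}$ with a sign. The derivatives in the block variables have total weight at most $L^{-d+C\sigma}\le L^{-c_0}$, so they are covered by adding a measure of mass one to $\lambda$.

\step2{Identification of the linear part}
Let $s_*=s_{J+1}$ and $e=\sum_{j=0}^J\cM_{s_*,s_j}k_j$. We claim that
\begin{equation}\label{e.id}
e\in L^{-c_1}\cT .
\end{equation}
Let $c_2>0$ be small in terms of $c_0$ and $d$, and assume that $\sigma\le c_2/4$. Let $\varphi_0\ge0$ be a bump of height one and width $L^{1-c_2}$, and let $\eta=L^{-c_0/2}$. We start a second system at time $s_*$ with intensity $\rho_{s_*}+\eta\varphi_0$. It is admissible. Its profile is $\rho+\eta\dot\rho+O(\eta^2L^{Cc_2})$, where $\dot\rho$ solves the linearized equation from $\varphi_0$.

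We write \eqref{e.one} for both systems and subtract. By \eqref{e.flat}, replacing $\mu$ by the profile costs $O_\prec(L^{d-c_0})$. The martingales are $O_\prec(L^{d/2})$, and $\cN_0[\mu]\prec\eta^2L^{d+C\sigma}$. Since $\xi_{s,t}[\dot\rho]=0$ and $\sum_j\dot\rho_{s_j}(k_j)=\int\varphi_0e$, we obtain
\[
\Big|\int\varphi_0\,e\Big|\le L^{d-c_0/2+Cc_2}.
\]
As $|\nabla e|\le C/R$, this gives $|e|\le L^{-c_2/2}$. By parabolic smoothing, $|\nabla^{j_*+1}e|\le CR^{-j_*-1}$. Interpolation proves \eqref{e.id} with $c_1=c_2/(2j_*+3)$.

\step3{Iteration}
Let $K_j=\sum_{i\le j}\cM_{s_j,s_i}k_i$, which belongs to $Cr_0^{-c}GR\,\cT$. Summation by parts gives
\[
\sum_{j=0}^J\mu_{s_j}(k_j)=\mu_{s_*}(e)+\sum_{j=0}^J\xi_{s_{j+1},s_j}[\mu](K_j).
\]
By \eqref{e.id}, the first term can be included in $\cN$. The other terms have the form of the left side of \eqref{e.one}, with test functions smaller by a factor $Cr_0^{-c}$. We apply \eqref{e.one} to them and repeat. After boundedly many rounds the remaining test functions are smaller than $L^{-d}$. The number of rounds determines $T_0$. The additional martingales go into $M'$. Their brackets are bounded by Lemma~\ref{l.QV} below.
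\end{proof}

\begin{lemma}\label{l.QV}
If $|F|+R|\nabla F|\le1$, then for every admissible system, at every time $t$,
\[
(F+\nabla V_F)\cdot\a(F+\nabla V_F)=\int\rho_t\,F\cdot\ab(\rho_t)F+O_\prec(r_0^{-c}L^d).
\]
\end{lemma}

\begin{proof}
We freeze $F$ on each cube $B$. The left side becomes a sum of variables bounded by $C(N_B+\ell^C)$, with finite range of dependence under $\P_{\rho_t}$. By Lemma~\ref{l.glob} and the entropy inequality, this sum is within $O_\prec(\ell^CL^{d-c_0})$ of its mean under $\P_{\rho_t}$. In computing the mean we may freeze the intensity near $B$. Then \eqref{e.R} with $v=\sum p\cdot x+p\cdot\Phi_B$ and $p=F(z_B)$ shows that the contribution of $B$ has $\E_B$-mean $N_B(p\cdot\ab(\rho_t(z_B))p+O(\omega_B))$.
\end{proof}

\subsection{Proof of Theorem~\ref{t.CLT}, with centering by the mean}
We take $\sigma$ small in terms of $c_1$, and write $Y_t=\mu_t-m_t$. Suppose that $Y_t(\varphi)\prec L^{d/2+\beta}$ for all $t$ and $\varphi\in\cT$, with $\beta\ge0$. This is trivially true for $\beta=d/2$.

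Let $\varphi$ satisfy \eqref{e.G}. We cut $[0,t]$ into an initial interval of length at most $T_0+R^2$, followed by intervals of length $R^2$ that start after $T_0$. The difference $\mu_t(\varphi)-\mu_0(\cM_{0,t}\varphi)$ is a telescoping sum of $O(L^{2\sigma})$ terms $\xi$, to which we apply Proposition~\ref{p.lin}. By \eqref{e.N1}, $\cN[\mu]-\cN[m]\prec L^{d/2+\beta-c_1+C\sigma}$. The martingales $M'$ have bounded overlap in time. After subtracting expectations, we obtain
\begin{equation}\label{e.rep}
Y_t(\varphi)=Y_0(\cM_{0,t}\varphi)+M(F+\nabla V_F)+O_\prec\big(r_0^{-c}GL^{d/2+1}+L^{d/2+\beta-c_1/2}\big),
\end{equation}
where $F_s=\nabla\cM_{s,t}\varphi+O(GR/L)$.

By Lemma~\ref{l.QV}, the martingale is $\prec GL^{d/2+1}$. Taking $G=1/R$, we may therefore replace $\beta$ by $\max(\sigma,\beta-c_1/2)$. After finitely many iterations,
\begin{equation}\label{e.conc}
Y_t(\varphi)\prec L^{d/2+\sigma}\qquad(\varphi\in\cT).
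\end{equation}

We now use \eqref{e.rep} with $\beta=\sigma$, $G=1/L$, and $\varphi$ a multiple of $h_j(\cdot/L)$. The error is $O_\prec(L^{d/2-c'})$ for some $c'>0$, and the other two terms are $\prec L^{d/2}$. This gives the tail bound. After summing over $j$ and dividing by $L^{d/2}$, the initial term is a Poisson integral. Its characteristic function is within $CL^{-1/2}$ of that of a Gaussian with variance $\int u_0H(0)^2$. By Lemma~\ref{l.QV}, the martingale $M$ has bracket within $O_\prec(L^{-c'})$ of the second term of $\mathsf v$. We stop $M$ when its bracket reaches $\mathsf v+1$, and conclude from $\bE[e^{\mathrm iM+\langle M\rangle/2}\mid\mu_0]=1$. \qed

\subsection{Comparison of two means}

\begin{lemma}\label{l.mean}
Let $\eta\in[L^{-c_1},L^{-2\sigma'}]$. Consider two admissible systems, started by time $s-T_0$, whose profiles are within $\eta$ of $\rho$ on $[s-T_0,t]$. The difference $w$ of their means satisfies, for $\varphi\in\cT$,
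\[
L^{-d}|\xi_{s,t}[w](\varphi)|\le C\Big(1+\frac{t-s}{R^2}\Big)\Big(L^{\sigma'}\eta\sup_{s'\in[s-T_0,t]}\|w_{s'}\|+L^{-d+C\sigma}\Big).
\]
\end{lemma}

\begin{proof}
By telescoping, we may assume that $t-s\le R^2$. We take expectations in Proposition~\ref{p.lin}(2). For each of the two systems, \eqref{e.N2} and \eqref{e.conc} give $\bE\,\cN[\mu]=\cN[m]+O(L^{C\sigma})$. We subtract and apply \eqref{e.N1}.
\end{proof}

\section{The Chapman--Enskog expansion}\label{s.CE}

In this section we prove Theorem~\ref{t.CE}. Over a short time, the mean is a differential polynomial of the initial intensity. Lemma~\ref{l.mean} forces these polynomials to form a flow once the initial layer has passed. Comparing systems of different sizes then shows that the generator of this flow converges.

We work in microscopic variables. We fix $\sigma$ small, and take $\sigma'$ small in terms of $\sigma$. We write $\er$ for a quantity bounded by $CL^{-d+C\sigma}$. Losses $L^{C'\sigma'}$, with $C'$ depending on $\sigma$, are absorbed into $\er$. We let $R$ be a power of $2$, and $T=KR^2$, where $K$ is a large constant chosen after $\sigma'$.

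\subsection{The mean over a short time}

\begin{lemma}\label{l.short}
There is $n_0$, depending only on $d$ and $\sigma$, and for each $t\le10T$ there is a map
\[
U_t[\rho_0]=\rho_0+\sum_{k=1}^{n_0}U_{t,k}[\rho_0],
\]
with $U_{t,k}$ a differential polynomial of order $k$, such that the following holds. If an admissible system has initial intensity $\rho_0$, with $\rho_0(L\,\cdot)$ bounded in $C^{n_0+1}$, then $\|m_t-U_t[\rho_0]\|\le\er$. The map $U_t$ depends on $R$ but not on $L$. The $j$-th derivatives of the coefficients of $U_{t,k}$ are at most $C_jL^{k-2\sigma+j\sigma'}$.
\end{lemma}

\begin{proof}
Let $\chi$ be an even smooth kernel of scale $R^{1/2}$ and integral one, whose moments of orders $1$ to $j_*$ vanish. Then $|\varphi-\varphi*\chi|\le L^{-d}$ for $\varphi\in\cT$, so it suffices to describe $m_t*\chi(x)$.

Fix $\rho_*$ with $|\rho_0(x)-\rho_*|\le\frac14L^{-\sigma'}$. We apply It\^o's formula to $\mu_s(\chi_s)$, where $\chi_s=p_{t-s}*\chi(\cdot-x)$. We then apply Proposition~\ref{p.exp}(2), with $A=\ab$ and with $F=\nabla\chi_s$ cut off at distance $RL^\ep$. This gives
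\[
m_t*\chi(x)=\rho_0(\chi_0)+\E_{\rho_0}\Theta+O(\er).
\]
For different $x$ we use translates of the same $\Theta$. By the chaos expansion and \eqref{e.chaos},
\[
\E_{\rho_0}\Theta=\sum_{m\ge0}\frac1{m!}\int\theta_m\,(\rho_0-\rho_*)^{\otimes m},\qquad\|\theta_m\|_{L^1}\le L^{d+2}\sqrt{m!}\,(CL^{\sigma'/2})^m .
\]
Since $|\rho_0-\rho_*|\le L^{-\sigma'}$ on $\mathsf B$, we can truncate the series at a bounded $m$. We then expand $\rho_0$ around $x$. Each derivative gains a factor $L^{-\sigma/2}$, so we can discard all terms of order above some $n_0(d,\sigma)$. Thus, up to $O(\er)$, $m_t*\chi(x)$ is a polynomial of bounded degree in $L^{\sigma'}(\rho_0(x)-\rho_*)$ and the variables $L^{|\alpha|}\partial^\alpha\rho_0(x)$.

These variables can be prescribed freely in a fixed box. By \eqref{e.flat}, $m_t*\chi(x)=\rho_0(x)+O(L^{-2\sigma})$. By equivalence of norms on polynomials, the difference between our polynomial and $\rho_0(x)$ has coefficients $O(L^{-2\sigma})$. Constant intensities are stationary, so the part of order zero is $\rho_0(x)+O(\er)$, and we replace it by $\rho_0(x)$. Finally, we glue the polynomials for different $\rho_*$ with a partition of unity of mesh $cL^{-\sigma'}$ in the variable $\rho_0(x)$.
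\end{proof}

\subsection{Formal maps}
Let $\sigma_1=\sigma/n_0$ and $n=n_0+\lceil d/\sigma_1\rceil$. The maps $\mathrm{id}+\sum_{k\ge1}\Psi_k$, with $\Psi_k$ a differential polynomial of order $k$, form a group under composition modulo terms of order above $n$. The part of order $k$ of $\Psi\circ\Psi'$ is $\Psi_k+\Psi'_k$, plus a polynomial in the coefficients of lower order and their derivatives. By this triangular structure, every $X=\sum_{k\ge1}X_k$ has a formal flow $e^{tX}$, which is polynomial in $t$. Every element of the group is $e^{TX}$ for a unique $X$.

We fix a compact interval $\mathsf J\subset(\rho_-,\rho_+)$ containing the range of $u_0$ in its interior. Let $|\Psi_k|_j$ be $L^{-k}$ times the $C^j(\mathsf J)$ norm of the coefficients of $\Psi_k$. All maps obtained from the $U_t$ by boundedly many compositions, inversions, logarithms and flows over times $O(T)$ satisfy
\begin{equation}\label{e.size}
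|\Psi_k|_j\le C_jL^{-k\sigma_1+j\sigma'}.
\end{equation}
Truncation at order $n$ therefore costs $O(L^{-d})$ when these maps act on profiles.

We write $\Psi\approx\Psi'$ if $|\Psi_k-\Psi'_k|_0\le\er$ for all $k$. This follows if $\Psi[\rho_0]-\Psi'[\rho_0]=O(\er)$ uniformly over $C^\infty$-bounded families of profiles. By interpolation with \eqref{e.size}, it implies $|\Psi_k-\Psi'_k|_j\le C_jL^{2j\sigma'}\er$. Hence the relation $\approx$ is preserved by the group operations.

\subsection{Proof of Theorem~\ref{t.CE}}
\step1{Restarting the system}
For $\tau\in[0,4T]$, let $S_\tau=U_T^{-1}\circ U_{T+\tau}$. We claim that
\begin{equation}\label{e.restart}
U_{t+\tau}\approx U_t\circ S_\tau\qquad(T\le t\le6T).
\end{equation}
Let $\rho_0$ be a smooth profile. We compare the system started from $\rho_0$ at time $0$ with the system started from $S_\tau[\rho_0]$ at time $\tau$. By \eqref{e.size}, the second system satisfies the assumptions of Lemma~\ref{l.short}, and the two profiles are within $CL^{-\sigma_1}$ on $[\tau,\tau+6T]$. The difference $w_s$ of the means satisfies $\|w_s-W_s\|\le\er$, where
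\[
W_s=U_s[\rho_0]-U_{s-\tau}[S_\tau[\rho_0]],\qquad|\nabla^jW_s|\le C_jL^{-j(1-\sigma')},\qquad W_{\tau+T}=O(\er).
\]
Let $\chi'$ be a kernel of scale $L^{1-2\sigma'}$ with enough vanishing moments that $W_s=W_s*\chi'+O(L^{-d})$. For $\varphi\in\cT$ and $0\le s'-s\le6T$, we integrate the backward equation in time and move the derivatives onto $\chi'$. This gives $\chi'*(\cM_{s,s'}\varphi-\varphi)\in L^{-\sigma}\cT$. Hence
\[
L^{-d}|w_s(\cM_{s,s'}\varphi-\varphi)|\le L^{-\sigma}\|w_s\|+\er .
\]
Lemma~\ref{l.mean} can thus be used in both directions of time, starting from $\tau+T$. For $\tau+T_0\le s'\le\tau+T$, it gives
\[
\sup_{s\in[s',\tau+6T]}\|w_s\|\le L^{-\sigma_1/2}\sup_{s\in[s'-T_0,\tau+6T]}\|w_s\|+\er .
\]
We iterate this bound $\lceil2d/\sigma_1\rceil$ times, which is possible if $K$ is large. We get $\|w_s\|\le\er$ on $[\tau+T,\tau+6T]$. Testing against translates of $\chi'$ gives $|W_s|\le\er$, which proves \eqref{e.restart}.

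\step2{A flow}
By \eqref{e.restart}, $S_{\tau+\tau'}\approx S_{\tau'}\circ S_\tau$ whenever $\tau+\tau'\le4T$. Let $E_\tau$ be the formal flow with $E_T=S_T$, and let $D_k(\tau)$ be the part of order $k$ of $S_\tau-E_\tau$. Assume by induction that the parts of order less than $k$ are $O(\er)$. Then
\[
D_k(\tau+\tau')=D_k(\tau)+D_k(\tau')+O(\er),\qquad D_k(T)=0 .
\]
For $\tau\in[0,T]$, this gives $2D_k(\tau)=D_k(2\tau\bmod T)+O(\er)$. Since $D_k$ is bounded, taking the supremum shows that $D_k=O(\er)$ on $[0,T]$, and then on $[0,4T]$. Thus $S_\tau\approx E_\tau$.

Let $B^R=U_T\circ E_{-T}$, and let $X^R$ be the generator of the flow $B^R\circ E_t\circ(B^R)^{-1}$. We have shown that
\begin{equation}\label{e.flow}
U_t\approx e^{tX^R}\circ B^R\qquad(T\le t\le5T).
\end{equation}

\step3{Convergence of the coefficients}
Choose $L$ such that both $R$ and $2R$ satisfy \eqref{e.par}. For $t\in[4T,5T]$, the two maps $e^{tX^R}\circ B^R$ and $e^{tX^{2R}}\circ B^{2R}$ describe the mean of the same system. They therefore agree up to $\er$, again by testing against $\chi'$. Both are polynomials of degree at most $n$ in $t$, so they agree up to $\er$ on $[0,5T]$. We evaluate them and their time derivatives at $t=0$. For any given $j_0$, if $\sigma'$ is small enough, the coefficients satisfy
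\[
\|B^R_k-B^{2R}_k\|_{C^{j_0}(\mathsf J)}\le CL^{k-d+C\sigma},\qquad\|X^R_k-X^{2R}_k\|_{C^{j_0}(\mathsf J)}\le CL^{k-2-d+C\sigma}.
\]
Assume that $C\sigma<1$, and sum over dyadic scales. The coefficients of $B^R_k$ converge for $k\le d-1$, and those of $X^R_k$ converge for $k\le d+1$. The distance to the limit is bounded by the corresponding right side above. For larger $k$, the coefficients themselves satisfy that bound.

Let $B$ and $X$ consist of the limits, with all higher orders set to zero. Then \eqref{e.flow} becomes
\begin{equation}\label{e.final}
U_t\approx e^{tX}\circ B\qquad(T\le t\le5T),
\end{equation}
where $B$ and $X$ no longer depend on $L$. By \eqref{e.flat}, we also have $U_t[\rho_0]=\rho_t+O(L^{-c_0/2})$. We expand $\rho_t$ in time and compare polynomials in $t$ as above. Letting $L\to\infty$, we find that $X_1=0$ and $X_2[\rho]=\nabla\cdot(\ab(\rho)\nabla\rho)$.

\step4{Macroscopic times}
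We take $j_0$ large in terms of $n$. We define $u^L$ from these $X_k$ and $B_k$, and set $\varrho_t=u^L(t/L^2,\cdot/L)$. The function $u^L$ solves \eqref{e.CE} up to $O(L^{-d})$, together with as many derivatives as we need. Taylor's formula in time gives $\varrho_{t+\tau}=e^{\tau X}[\varrho_t]+O(\er)$ for $\tau\le5T$.

Let $m^0$ be the mean of the original system. For $i\ge1$, let $m^i$ be the mean of the system started at time $iT$ with intensity $B^{-1}[\varrho_{iT}]$. All these systems are admissible, and their profiles are within $C/L$ of the profile $\rho$ of the original one. By Lemma~\ref{l.short} and \eqref{e.final},
\begin{equation}\label{e.win}
\|m^i_t-\varrho_t\|\le\er\qquad\text{for }t\in[(i+1)T,(i+5)T].
\end{equation}
Hence $w=m^i-m^{i+1}$ satisfies $\|w_t\|\le\er$ on $[(i+2)T,(i+3)T]$. We apply Lemma~\ref{l.mean} with $s=(i+3)T$ and $\eta=L^{-c_1}$, and obtain
\[
\sup_{t\ge(i+2)T}\|w_t\|\le L^{-c_1+C\sigma}\sup_{t\ge(i+2)T}\|w_t\|+\er .
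\]
This supremum is therefore $O(\er)$.

Given $t\in[T,CL^2]$, choose $i$ with $t\in[(i+1)T,(i+2)T]$. We sum the $O(L^{2\sigma})$ consecutive differences between $m^0$ and $m^i$, and use \eqref{e.win}. The result is
\[
\|m^0_t-\varrho_t\|\le CL^{-d+C\sigma}.
\]

\step5{Uniqueness and smoothness}
An expansion with error $o(L^{-d+1})$ determines $u^{(0)},\dots,u^{(d-1)}$ at positive times. Letting $t\downarrow0$ in $u^{(k)}$ and in its equation then determines $B_k[u_0]$ and $X_{k+2}[u_0]$, by induction on $k$. Since $u_0$ is arbitrary, the coefficients are unique. In particular, they do not depend on $\sigma$, $\sigma'$, $j_0$ or $\mathsf J$. They are therefore defined and smooth on $(0,\infty)$, and we may take $\sigma$ arbitrarily small in Step 4. This proves Theorem~\ref{t.CE}.

Finally, replacing the mean by $u^L$ changes $Y^L_t(h)$ by $O(L^{-d/2+\ep})$. This completes the proof of Theorem~\ref{t.CLT}. \qed

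\end{document}
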